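\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=3.2cm]{geometry}

\newcommand*{\tree}{\mathcal{T}_{d,k}}
\newcommand*{\treed}{\mathcal{T}_d}
\newcommand*{\Daaut}{\mathrm{AAut}_{D}(\mathcal{T}_{d,k})}
\newcommand*{\Gaaut}{\mathrm{AAut}_{G}(\mathcal{T}_{d,k})}
\newcommand*{\Sym}{\mathrm{Sym}}
\newcommand*{\comb}{\mathrm{comb}}
\newcommand*{\pr}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmq}[thm]{Remark}

\title[Dehn functions of almost automorphism groups]{A nearly quadratic isoperimetric inequality for tree almost automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

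\begin{abstract}
We prove that the Dehn function of each of the tree almost automorphism groups $\Daaut$ lies between $n^2$ and $n^2\log n$. This family contains Neretin's groups and the Higman--Thompson groups $V_{d,k}$. For Thompson's group $V$ and for the Neretin group of the trivalent tree, the best previous upper bound was $n^6$.

The same estimates hold for the almost automorphism group associated with any closed regular branch group.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Almost automorphism groups}

Fix $d\geq2$ and $k\geq1$. Let $\tree$ be the rooted tree in which the root has $k$ children and every other vertex has $d$ children, and write $\treed=\mathcal{T}_{d,d}$. An almost automorphism of $\tree$ cuts the boundary into finitely many cones, and maps each of them onto a cone by an isomorphism of the corresponding subtrees. If all the local permutations of these isomorphisms are required to lie in a subgroup $D\leq\Sym(d)$, one obtains a totally disconnected locally compact group $\Daaut$, see \cite{CDM}. For $D=\Sym(d)$ and $k=2$ this is Neretin's group $\mathcal{N}_d$ \cite{Ner}. For trivial $D$ it is the Higman--Thompson group $V_{d,k}$ \cite{Hig}, and $V_{2,1}$ is Thompson's group $V$.

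\subsection*{Dehn function}

A locally compact group with a compact generating set $S$ is compactly presented if, for some $L$, every relation between elements of $S$ is a product of conjugates of relations of length at most $L$. Its Dehn function $\delta(n)$ is the number of conjugates needed, in the worst case, for a relation of length at most $n$. We write $f\preccurlyeq g$ if $f(n)\leq cg(cn)+cn+c$ for some constant $c$. Up to the associated equivalence, $\delta$ depends neither on $S$ nor on $L$, provided $L$ is large. We refer to \cite{CH} for background.

Le Boudec \cite[Theorems 1.1 and 1.2]{LB} proved that $\Daaut$ is compactly presented, and that its Dehn function is bounded by that of $V_{d,k}$. Guba's estimate $\delta_V\preccurlyeq n^{11}$ \cite{Gub00} then gave the same estimate for $\mathcal{N}_2$, and Le Boudec suggested that a polynomial bound should hold for every $d$. Sauer and Thumann \cite{ST} later showed that these groups are of type $F_\infty$.

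Thompson's groups $F$ and $T$ have quadratic Dehn function, by theorems of Guba \cite{Gub06} and Migliorini \cite{Mig}, and the same is conjectured for $V$. The best upper bound so far is $\delta_V\preccurlyeq n^6$, due to Lorrain \cite{Lor}; it passes to $\mathcal{N}_2$ by \cite{LB}. For general $d$ and $k$, Weis \cite{Wei} proved that the \emph{homological} filling functions of $V_{d,k}$ are polynomially bounded.

Our first result determines the Dehn function of all these groups up to a logarithmic factor.

\begin{thm}\label{thma}
For all $d\geq2$, $k\geq1$ and $D\leq\Sym(d)$, the Dehn function $\delta$ of $\Daaut$ satisfies
\[ n^2\preccurlyeq\delta(n)\preccurlyeq n^2\log n. \]
\end{thm}

\begin{cor}
Thompson's group $V$, the Higman--Thompson groups $V_{d,k}$ and Neretin's groups $\mathcal{N}_d$ all have Dehn function $\preccurlyeq n^2\log n$.
\end{cor}

The lower bound is already observed in \cite{LB}, and the new statement is the upper bound. It shows that $\log\delta(n)/\log n$ tends to $2$. We do not know whether the factor $\log n$ can be removed, so the conjecture that $\delta_V$ is exactly quadratic is not settled here.

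\subsection*{Almost automorphism groups associated with closed regular branch groups}

One may more generally ask that the isomorphisms between subtrees belong to a self-similar group $G\leq\mathrm{Aut}(\treed)$. This defines a group $\Gaaut$. Self-similarity means that $G$ is contained in $G\wr\Sym(d)$, the group of automorphisms of $\treed$ whose first level sections lie in $G$.

\begin{thm}\label{thmb}
Let $G\leq\mathrm{Aut}(\treed)$ be a closed self-similar group having finite index in $G\wr\Sym(d)$. Then $\Gaaut$ is compactly presented, and its Dehn function satisfies $n^2\preccurlyeq\delta(n)\preccurlyeq n^2\log n$.
\end{thm}

Theorem \ref{thma} is the case where $G$ is the infinitely iterated wreath product of $D$, for which the index is $[\Sym(d):D]$. The hypothesis also holds for every closed regular branch group, since such a group contains $K^d$ for a finite index subgroup $K$. In \cite[Theorem 1.4]{LB}, compact presentability is obtained when $G$ is the closure of a finitely generated contracting group which is regular branch over a congruence subgroup, with no estimate on the Dehn function. Theorem \ref{thmb} applies for instance to the topologically simple group of Barnea, Ershov and Weigel \cite{BEW}, which contains the profinite completion of the Grigorchuk group as an open subgroup.

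\subsection*{Strategy}

The word length of an element of $V$ can exceed the size of its tree diagram by a logarithmic factor \cite{Bir}, so that passing to normal forms may lengthen a relation. We avoid normal forms. We view a relation as a loop in a graph of forests with boundedly many components, and we establish two facts.
\begin{enumerate}[(1)]
\item A leaf that stays at depth at most $h$ along a loop of length $\ell\geq h$ can be pulled out of the loop at cost $O(h\ell)$.
\item Any path can be replaced by a path of comparable length along which all trees have logarithmic depth.
\end{enumerate}
Pulling out $O(\ell)$ leaves of depth $O(\log\ell)$ then costs $O(\ell^2\log\ell)$.

Several ingredients have earlier sources. Our graph enlarges the $1$-skeleton of the complexes of Brown, Stein and Farley \cite{Bro,Ste,Far}; compare \cite{ST} in the locally compact case. The idea behind (2) comes from data structures. Bose, Collette, Fagerberg and Langerman \cite[Theorem 5]{BCFL} simulate any binary search tree algorithm, with constant overhead, on a tree of logarithmic height. They do so by storing the heavy paths of \cite{SlT} in weighted stacks. We prove a variant of their result adapted to our moves. The final dyadic subdivision of a loop into triangles is a standard device, used for $F$ in \cite{Gub06}.

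\subsection*{Organization}

Section \ref{sec-aaut} sets up the groups. In Section \ref{sec-forest} we introduce the graph of forests and reduce the upper bound to a statement about it. Fact (1) is proved in Section \ref{sec-extract} and is used in Section \ref{sec-shallow} to fill loops of small depth. Fact (2) is proved in Section \ref{sec-balance}. Section \ref{sec-proof} completes the proof of Theorem \ref{thmb}.

\section{Tree almost automorphisms}\label{sec-aaut}

From now on $G$ is as in Theorem \ref{thmb}.

\subsection{Pieces and partitions}

Let $C=\{1,\dots,d\}^{\mathbb{N}}$ and $\Omega=\{1,\dots,k\}\times C$ be the boundaries of $\treed$ and $\tree$. If $u$ is a vertex of $\treed$, or a vertex of $\tree$ other than the root, we denote by $\iota_u$ the map $w\mapsto uw$ defined on $C$. Its image is a \emph{cone}. A homeomorphism between clopen subsets of $C$ or $\Omega$ is \emph{of type $G$} if it is locally of the form $uw\mapsto v\,g(w)$ with $g\in G$. By self-similarity, such maps are stable under composition, inversion and restriction to clopen sets. The group $\Gamma=\Gaaut$ consists of the homeomorphisms of $\Omega$ of type $G$.

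\begin{defi}
A \emph{piece} is a class $[\varphi]=\varphi G$, where $\varphi$ is a homeomorphism of type $G$ from $C$ onto a clopen subset of $\Omega$. This subset is the \emph{support} of the piece. The \emph{children} of $[\varphi]$ are the $d$ pieces $[\varphi\iota_1],\dots,[\varphi\iota_d]$. A \emph{partition} is a finite set of pieces whose supports partition $\Omega$.
\end{defi}

By self-similarity, the set of children does not depend on the representative $\varphi$. Replacing a piece of a partition by its children is called a \emph{split}, and the inverse operation is a \emph{merge}. A \emph{refinement} of a partition is the result of a sequence of splits. The group $\Gamma$ acts on partitions by composition on the left, and this action preserves splits. We put $P_0=\{[\iota_1],\dots,[\iota_k]\}$.

\begin{lem}\label{lem-pieces}
\begin{enumerate}[(i)]
\item Any $d$ pieces with disjoint supports are the children of at least one piece, and of only finitely many.
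\item Every partition has a refinement in common with $P_0$.
\item $\Gamma$ is transitive on the partitions of any given cardinality.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Gluing representatives gives one such piece $[\varphi]$. The others are the $[\varphi g]$ with $g\in G\wr\Sym(d)$, and $G$ has finite index in this group.

(ii) If $u$ is long enough, then $[\varphi\iota_u]$ is of the form $[\iota_v]$. A partition consisting of pieces $[\iota_v]$ refines $P_0$.

(iii) To send $\{[\varphi_i]\}$ to $\{[\psi_i]\}$, glue the maps $\psi_i\varphi_i^{-1}$.
\end{proof}

\subsection{Topology}

The subgroup $\Gamma_P$ fixing each piece of a partition $P$ is isomorphic to the compact group $G^{|P|}$. If $P'$ is obtained from $P$ by a split, then $\Gamma_P\cap\Gamma_{P'}$ is closed and of finite index, hence open, in both groups, and it inherits the same topology from both. By Lemma \ref{lem-pieces}(ii), there is therefore a unique group topology on $\Gamma$ for which $\Gamma_{P_0}=G^k$ is a compact open subgroup. This is the topology used in \cite{LB}. The stabilizer of every partition is compact and open.

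The group $\Gamma$ is compactly generated. Indeed each of its elements is a product of an element of $V_{d,k}$ and of elements that act like $G$ on one proper cone and trivially elsewhere. Any proper cone can be sent to any other by a prefix replacement extending to an element of $V_{d,k}$. So $\Gamma$ is generated by $V_{d,k}$, which is finitely generated \cite{Hig}, and by one compact copy of $G$. We fix a compact symmetric generating set $S$. Compact subsets of $\Gamma$ are bounded for the corresponding word metric.

\section{The graph of forests}\label{sec-forest}

\subsection{Forests}

From now on, a \emph{tree} is either a piece or an unordered pair $\pr st$ of trees. It is thus a finite rooted binary tree whose leaves are pieces. The pair $\pr st$ is purely formal, and is not a merge. We write
\[ \comb(t_1,\dots,t_m)=\langle\cdots\langle\pr{t_1}{t_2},t_3\rangle\cdots,t_m\rangle . \]

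\begin{defi}
A \emph{forest} is a finite set of trees, called its \emph{components}, whose leaves are distinct and form a partition. The graph $Z_q$ has as vertices the forests with at most $q$ components. Its edges are of two kinds.
\begin{itemize}
\item A \emph{pairing} replaces two components $s,t$ by $\pr st$. Its inverse is an \emph{unpairing}.
\item A \emph{split} replaces a component which is a single piece by its children, as $d$ components. Its inverse is a \emph{merge}.
\end{itemize}
\end{defi}

A forest is \emph{flat} if all its components are pieces. The flat forests span a subgraph $Y_q$ of $Z_q$, whose vertices are the partitions with at most $q$ pieces.

Paths are written from left to right and may contain stationary steps. The length of $\gamma$ is denoted by $|\gamma|$. The \emph{depth} of a forest is the largest depth of a leaf in its component, and the depth of a path is the largest depth of its forests. A path has \emph{size at most $\ell$}, where $\ell\geq2$, if it has length at most $\ell$ and each of its forests has at most $\ell$ leaves. A path is \emph{monotone} if all its splits come before all its merges. The inverse of a monotone path is monotone.

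\subsection{Area}

The \emph{$L$-area} of a loop in a graph is the least number of conjugates of loops of length at most $L$ whose product equals that loop, up to backtracking. It is invariant under conjugation. For two paths with the same endpoints, we say that $\gamma\simeq\gamma'$ \emph{at cost $A$} if $\gamma^{-1}\gamma'$ has area at most $A$. A Lipschitz map between graphs does not increase area, provided $L$ is multiplied by the Lipschitz constant. Two paths that modify disjoint sets of components commute at a cost equal to the product of their lengths.

We use the following convention. An area or a cost concerning paths in $Z_q$ is always an $L$-area in a larger graph $Z_{q'}$. The numbers $L$ and $q'$, and the constants in $O(\cdot)$, depend only on $d$ and $q$. The value of $q$ stays fixed throughout each induction below.

Our main technical result is the following.

\begin{thm}\label{thm-loops}
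Every loop of length $n\geq2$ in $Y_q$, viewed in $Z_q$, has area $O(n^2\log n)$.
\end{thm}

\begin{prop}\label{prop-reduction}
Theorem \ref{thm-loops} implies that $\Gamma$ is compactly presented, with Dehn function $\preccurlyeq n^2\log n$.
\end{prop}

\begin{proof}
We first define a Lipschitz map $Z_q\to\Gamma$, for any $q$. Attach to each tree $t$ with disjointly supported leaves a set $\rho(t)$ of at most $d-1$ pieces, as follows. For a piece $f$, let $\rho(f)=\{f\}$. Let $\rho(\pr st)=\rho(s)\cup\rho(t)$ if this set has fewer than $d$ elements. Otherwise choose $d$ of its elements and merge them, using Lemma \ref{lem-pieces}(i); at most $d-1$ pieces remain. Taking the union over all components gives a map $\rho\colon Z_q\to Y_{(d-1)q}$. It sends adjacent forests to equal or adjacent partitions, and it fixes flat forests.

Next choose one partition $P^{(m)}$ of each possible cardinality $m$, with $P^{(k)}=P_0$. For each partition $P$, choose $g_P\in\Gamma$ with $g_PP^{(|P|)}=P$. If $P$ and $P'$ are adjacent, then $g_P^{-1}g_{P'}$ sends $P^{(|P'|)}$ to a neighbour of $P^{(|P|)}$. Each partition has finitely many neighbours and a compact stabilizer. So $P\mapsto g_P$ is Lipschitz on each graph $Y_q$. Composing with $\rho$ gives a Lipschitz map $\Phi\colon Z_q\to\Gamma$, and $\Phi(gP_0)$ is at bounded distance from $g$ for all $g\in\Gamma$.

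Now let $s_1\cdots s_n=1$ be a relation, and put $g_i=s_1\cdots s_i$. There are finitely many partitions $sP_0$ with $s\in S$, and each is joined to $P_0$ by splits and merges. Hence, for some $q$ depending only on $S$, the partitions $g_iP_0$ and $g_{i+1}P_0$ are joined in $Y_q$ by a path of bounded length. These paths form a loop $\gamma$ of length $O(n)$, which has area $O(n^2\log n)$ in some fixed $Z_{q'}$. Its image under $\Phi\colon Z_{q'}\to\Gamma$ therefore has area $O(n^2\log n)$ in the Cayley graph. This image differs from the given relation by $n$ loops of bounded length.
\end{proof}

\section{Extracting a leaf}\label{sec-extract}

The aim of this section is Proposition \ref{prop-extract}. We first work in an auxiliary graph, in which combs are treated as stacks.

\subsection{Piles}

A \emph{rack} consists of eight \emph{piles}, numbered $0,\dots,7$, and of a set of at most $q$ \emph{free} trees. Each pile is a possibly empty list of trees, read from bottom to top. All the leaves together must form a partition. Two racks are adjacent if they differ by one of the following operations:
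\begin{itemize}
\item a pairing, unpairing, split or merge among the free trees;
\item a \emph{push} of a free tree onto a pile, or the inverse \emph{pop};
\item the move $(p\to p')$ of the top tree of the pile $p$ onto the pile $p'$.
\end{itemize}
In this subsection, costs are $4$-areas in the graph of racks. A move between two piles commutes, at cost $1$, with any operation involving neither of them.

For distinct piles $p,p',a$, the path
\[ \tau^a_m(p,p')=(p\to a)^m(a\to p')^m \]
transfers the top $m$ trees of $p$ onto $p'$ and preserves their order. Note that
\[ \tau^a_{m+m'}(p,p')=(p\to a)^m\,\tau^a_{m'}(p,p')\,(a\to p')^m. \]
Let $e$ be a fourth pile, and let $\sigma$ be a path with the same endpoints as the middle factor, involving neither $a$ nor $e$. Then
\begin{equation}\label{eq-park}
(p\to a)^m\,\sigma\,(a\to p')^m\simeq\tau^a_m(p,e)\,\sigma\,\tau^a_m(e,p')\quad\text{at cost }m|\sigma|.
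\end{equation}
Indeed, on the right-hand side one can commute $(a\to e)^m$ with $\sigma$ and cancel it against $(e\to a)^m$.

\begin{lem}\label{lem-aux}
If $p,p',a,b$ are distinct piles, then $\tau^a_m(p,p')\simeq\tau^b_m(p,p')$ at cost $O(m^2)$.
\end{lem}

\begin{proof}
Let $T(n)$ be the supremum of these costs over all $m\leq n$, all choices of the four piles and all initial racks. We have $T(1)\leq1$.

Let $m\leq4n$, and write $m=m_1+m_2+m_3+m_4$ with $0\leq m_i\leq n$. Call $c,e_1,e_2,e_3$ the four remaining piles, and put
\[ \sigma_4=\tau^c_{m_4}(p,p'),\qquad \sigma_i=\tau^c_{m_i}(p,e_i)\,\sigma_{i+1}\,\tau^c_{m_i}(e_i,p')\quad(i=3,2,1). \]
We have $\tau^a_{m_4}(p,p')\simeq\sigma_4$ at cost $T(n)$. The path $\sigma_{i+1}$ involves neither $a$ nor $e_i$. So for $i=3,2,1$ in turn,
\begin{align*}
\tau^a_{m_i+\dots+m_4}(p,p')&\simeq(p\to a)^{m_i}\,\sigma_{i+1}\,(a\to p')^{m_i}\\
&\simeq\tau^a_{m_i}(p,e_i)\,\sigma_{i+1}\,\tau^a_{m_i}(e_i,p')\simeq\sigma_i .
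\end{align*}
The first step is the previous case, the second is \eqref{eq-park} and costs $O(n^2)$, and the third costs $2T(n)$. Hence $\tau^a_m(p,p')\simeq\sigma_1$ at cost $7T(n)+O(n^2)$. The same holds with $b$ in place of $a$, so that
\[ T(4n)\leq14\,T(n)+O(n^2). \]
Since $14<4^2$, it follows that $T(n)=O(n^2)$.
\end{proof}

We now reserve the pile $0$ for transfers, and write $\tau_m=\tau^0_m$. Let $p,p',e$ be distinct non-zero piles. We change the auxiliary pile of the middle factor by Lemma \ref{lem-aux}, apply \eqref{eq-park}, and change it back. This gives
\begin{equation}\label{eq-cut}
\tau_{m+j}(p,p')\simeq\tau_m(p,e)\,\tau_j(p,p')\,\tau_m(e,p')\quad\text{at cost }O((m+j)^2).
\end{equation}

\begin{lem}\label{lem-lift}
Let $p,p'$ be distinct non-zero piles, and let $u$ be a path involving only $p$ and the free trees. Let $K$ be a bottom segment of $p$ from which $u$ never removes a tree. Assume that the number of trees above $K$ is $m$ at the beginning of $u$, is $m'$ at the end, and is at most $h\geq1$ throughout. Denote by $u^{p'}$ the same sequence of operations with $p'$ in place of $p$. Then
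\begin{equation}\label{eq-lift}
u\;\tau_{m'}(p,p')\simeq\tau_m(p,p')\;u^{p'}
\end{equation}
at cost $O(h(|u|+h))$.
\end{lem}

\begin{proof}
Call the situation \emph{tight} if $K$ is as long as possible. In that case the pile equals $K$ at some moment, so there are never more than $|u|$ trees above $K$. Let $\Lambda(\ell)$ be the supremum of the costs of \eqref{eq-lift} over all tight situations with $|u|\leq\ell$. We have $\Lambda(1)\leq1$.

Consider an arbitrary situation. Let $m_0,m_0'$ be the values of $m,m'$ in the tight situation for the same path $u$, and put $j=m-m_0=m'-m_0'$. Choose a third non-zero pile $e$. Then
\begin{align*}
u\,\tau_{m'}(p,p')&\simeq u\,\tau_{m'_0}(p,e)\,\tau_j(p,p')\,\tau_{m_0'}(e,p')\\
&\simeq\tau_{m_0}(p,e)\,u^e\,\tau_j(p,p')\,\tau_{m'_0}(e,p')\\
&\simeq\tau_{m_0}(p,e)\,\tau_j(p,p')\,u^e\,\tau_{m'_0}(e,p')\\
&\simeq\tau_{m_0}(p,e)\,\tau_j(p,p')\,\tau_{m_0}(e,p')\,u^{p'}\\
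&\simeq\tau_m(p,p')\,u^{p'}.
\end{align*}
The first and last steps are \eqref{eq-cut}. The second and fourth are tight instances of \eqref{eq-lift}. The third is a commutation, since $u^e$ involves none of the piles $0,p,p'$. So in every situation the cost is at most
\begin{equation}\label{eq-cost}
2\Lambda(|u|)+O((h+|u|)^2).
\end{equation}

If $u$ is cut into subpaths, then \eqref{eq-lift} for $u$ follows from \eqref{eq-lift} for each subpath, with the same $K$. Cut a tight path of length at most $3\ell$ into three subpaths of length at most $\ell$, and apply \eqref{eq-cost} to each of them. We get
\[ \Lambda(3\ell)\leq6\Lambda(\ell)+O(\ell^2), \]
and $\Lambda(\ell)=O(\ell^2)$ because $6<3^2$. In general, cut $u$ into at most $1+|u|/h$ subpaths of length at most $h$. Each of them costs $O(h^2)$ by \eqref{eq-cost}.
\end{proof}

\subsection{Extraction}

To \emph{delete} a leaf from a forest means to remove it and to suppress its parent, if it has one. This does not increase the depth of any other leaf. If $f$ is a leaf of a forest $x$, we denote by $x[f]$ the forest obtained by deleting $f$ and adding it back as a separate component. If $f$ is a leaf of every forest of a path $\gamma$, doing so at each time gives a path $\gamma[f]$. The edges that pair or unpair $f$ itself become stationary.

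\begin{prop}\label{prop-extract}
For each forest $x$ and each leaf $f$ of $x$ there is a path $\varepsilon_f(x)$ from $x$ to $x[f]$, trivial when $f$ is a component of $x$, with the following property. Let $\gamma$ be a path in $Z_q$ from $x$ to $y$. Assume that $f$ is a leaf of every forest of $\gamma$, at depth at most $h\geq1$. Then
\[ \gamma\,\varepsilon_f(y)\simeq\varepsilon_f(x)\,\gamma[f]\quad\text{at cost }O(h(|\gamma|+h)). \]
\end{prop}

\begin{proof}
Replacing each non-empty pile by its comb sends a rack to a forest, and sends an edge to a path of length at most $2$ in $Z_{q+9}$. So costs in the graph of racks bound costs in $Z_{q+9}$.

The component of $x$ containing $f$ can be written uniquely as $\comb(f,s_1,\dots,s_m)$, where $m$ is the depth of $f$. Lift $x$ to the rack in which the pile $1$ is $(f,s_1,\dots,s_m)$, the other piles are empty and the other components are free. Deleting $f$ from its component leaves $\comb(s_1,\dots,s_m)$. Hence the image of $\tau_m(1,2)$ is a path from $x$ to $x[f]$, which we take as $\varepsilon_f(x)$.

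Lifting each forest of $\gamma$ in this way gives a path $u$ of racks. An edge of $\gamma$ that modifies the component of $f$ becomes a push or a pop on the pile $1$, and any other edge is an operation on the free trees. The image of $u^{2}$, the path using the pile $2$ instead of the pile $1$, is $\gamma[f]$. We conclude by Lemma \ref{lem-lift} with $K=(f)$.
\end{proof}

\section{Loops of small depth}\label{sec-shallow}

In this section $h\geq1$. A path of size at most $\ell$ has depth less than $\ell$, so we may assume that $h\leq\ell$. Each use of Proposition \ref{prop-extract} then costs $O(h\ell)$.

\begin{lem}\label{lem-formal}
Let $\gamma$ be a loop in $Z_q$ of size at most $\ell$ and depth at most $h$, without splits or merges. Then $\gamma$ has area $O(h\ell^2)$.
\end{lem}

\begin{proof}
All the forests of $\gamma$ have the same leaves $f_1,\dots,f_N$, with $N\leq\ell$. Let $\gamma_i$ be the loop obtained by deleting $f_1,\dots,f_i$ from every forest of $\gamma$ and adding the fixed component $\comb(f_1,\dots,f_i)$. It is a loop of length at most $\ell$ in $Z_{q+1}$, along which $f_{i+1}$ has depth at most $h$. We have $\gamma_0=\gamma$, and $\gamma_N$ is stationary.

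By Proposition \ref{prop-extract}, the areas of $\gamma_i$ and $\gamma_i[f_{i+1}]$ differ by $O(h\ell)$. The pairing of $f_{i+1}$ with the fixed component commutes with every edge of $\gamma_i[f_{i+1}]$. So the areas of $\gamma_i[f_{i+1}]$ and $\gamma_{i+1}$ differ by at most $\ell$. Summing over $i$ gives the result.
\end{proof}

\begin{prop}\label{prop-monotone}
Every monotone loop in $Z_q$ of size at most $\ell$ and depth at most $h$ has area $O(h\ell^2)$.
\end{prop}

\begin{proof}
Let $\gamma$ be such a loop. Counting leaves shows that it has as many merges as splits. By Lemma \ref{lem-formal}, it suffices to remove one split and one merge at cost $O(h\ell)$, while keeping all the hypotheses with the same $q$, $\ell$ and $h$.

Let $P$ be the initial partition, and $P'$ the partition reached after the last split. Both the splits of $\gamma$ and its merges, read backwards, lead from $P$ to $P'$. In any sequence of splits from $P$ to $P'$, the same pieces get split. They are those pieces of $P$, and descendants of pieces of $P$, whose support strictly contains the support of a piece of $P'$.

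Let $f$ be the last piece split by $\gamma$, and let $f_1,\dots,f_d\in P'$ be its children. By the previous paragraph, some later edge merges them back into $f$. They remain leaves in between, since no split is available to recreate them. Thus $\gamma$ has a subpath $\sigma\eta\mu$, where $\sigma$ splits $f$ and $\mu$ merges $f_1,\dots,f_d$ into $f$. The $f_i$ are leaves all along $\eta$, and they are components at both ends of $\eta$.

Let $\eta'$ be obtained from $\eta$ by deleting $f_2,\dots,f_d$ and writing $f$ in place of $f_1$. This is a path in $Z_q$ with the same endpoints as $\sigma\eta\mu$. It has size at most $\ell$, length at most $|\eta|$ and depth at most $h$. We have
\[ \sigma\,\eta\,\mu\simeq\sigma\;\eta[f_1]\cdots[f_d]\;\mu\simeq\eta'[f]\simeq\eta'. \]
The first step uses Proposition \ref{prop-extract} $d$ times, and the last step uses it once; all the paths $\varepsilon$ involved are trivial. In the middle step, $\sigma$ commutes with a path that does not touch $f_1,\dots,f_d$, and then cancels against $\mu$. The total cost is $O(h\ell)$, and replacing $\sigma\eta\mu$ by $\eta'$ gives the required loop.
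\end{proof}

\section{Balancing a path}\label{sec-balance}

In this section we construct paths and estimate no area. Lemma \ref{lem-store} and Proposition \ref{prop-balance} are variants of the weighted stacks and of the simulation theorem of \cite{BCFL}.

\subsection{Weighted piles}

The comb of a long pile is deep. The next lemma gives another encoding of a pile by a tree, in which heavy entries stay close to the root.

\begin{lem}\label{lem-store}
Let $r\geq1$ be an integer. Suppose that an initially empty pile undergoes $n$ pushes and pops of trees, called \emph{items}. Suppose that each item has a weight at least $1$, and that the total weight of the pile is always less than $2^r$. Then at each stage one can assemble the items of the pile by pairings into a tree $\Sigma$, empty if the pile is empty, so that the following hold.
\begin{enumerate}[(i)]
\item For every integer $\lambda\geq1$, an item of weight at least $2^{r-\lambda}$ has depth at most $14\lambda$ in $\Sigma$.
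\item The successive changes of $\Sigma$ can be carried out with $O(n)$ pairings and unpairings in total. These never unpair an item, use a bounded number of components at a time, and keep all items at depth $O(r)$.
\end{enumerate}
The implied constants are absolute.
\end{lem}

\begin{proof}
\emph{Construction.} We use \emph{stations} $(j,i)$, with $j,i\geq0$. Each station $(j,i)$ has the successor $(j,i+1)$, and $(j,0)$ has the further successor $(j+1,0)$. So the stations form a tree rooted at $(0,0)$, in which $(j,i)$ is at distance $i+j$ from the root. Each station has a \emph{buffer}, which is a list of at most three \emph{entries}, initially empty. Operations at a station are defined recursively.
\begin{itemize}
\item To push an entry, append it to the buffer. If the buffer now has four entries, remove the two oldest, pair them, and push the pair at a successor. From $(j,0)$, the pair goes to $(j,1)$ if its total weight is at least $2^{r-j}$, and to $(j+1,0)$ otherwise.
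\item To pop, first check whether the buffer is empty. If it is, consider the last pair that was sent and has not been recalled. Pop it from the successor that received it, unpair it, and put its two halves back in the buffer in their former order. In either case, then remove and return the newest entry of the buffer.
\end{itemize}
By induction, a pop at a station returns the last entry pushed there and not yet returned. We perform the operations of the given pile at $(0,0)$. An entry at $(j,i)$ is then a complete binary tree of depth $i+j$ over the items.

The \emph{code} of a station is the comb of the entries of its buffer and of the codes of its successors, empty terms being omitted. It is a comb of at most five terms. We let $\Sigma$ be the code of $(0,0)$.

\emph{Depth.} Suppose that an item of weight at least $2^{r-\lambda}$ lies in an entry at $(j,i)$. If $j\geq1$, the item went from $(j-1,0)$ to $(j,0)$ inside a pair of weight less than $2^{r-j+1}$. Hence $j\leq\lambda$. If $i\geq1$, the entry is made of $2^{i-1}$ pairs sent from $(j,0)$ to $(j,1)$, each of weight at least $2^{r-j}$. As the total weight is less than $2^r$, we get $i\leq j$. Therefore $i+j\leq2\lambda$, and the depth of the item in $\Sigma$ is at most
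\[ 4(i+j+1)+(i+j)\leq10\lambda+4\leq14\lambda. \]
This proves (i). Taking $\lambda=r$ shows that only stations with $i+j\leq2r$ are ever used.

\emph{Number of operations.} Say that an operation at a station \emph{propagates} if it causes an operation at a successor. This happens only for a push on a buffer with three entries, or for a pop on an empty buffer. Afterwards the buffer has two entries or one, so the next operation at that station does not propagate. The first operation at a station does not propagate either. Hence there are at most $n/2^m$ operations at distance $m$ from the root, and at most $2n$ in all.

To carry out an operation at a station, we take its code apart into at most five terms, update the buffer, and reassemble the code. If the operation propagates, we put the terms that the successor does not need on top of one auxiliary comb. We then carry out the operation at the successor and take these terms back. This uses a bounded number of pairings and unpairings per operation, and a bounded number of components at a time. The auxiliary comb has $O(r)$ terms, and items have depth $O(r)$ in every entry and in every code. This proves (ii).
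\end{proof}

We call $\Sigma$ the \emph{store} of the pile.

\subsection{Paths of logarithmic depth}

\begin{prop}\label{prop-balance}
Let $\gamma$ be a path in $Z_q$ of size at most $\ell$, whose endpoints have depth at most $h$. Then there is a path in $Z_{q+O(1)}$ with the same endpoints and the same sequence of splits and merges, of size $O(\ell)$ and of depth at most $h+O(\log\ell)$.
\end{prop}

\begin{proof}
Let $x_0,\dots,x_n$ be the forests of $\gamma$. Call a subtree of $x_i$ \emph{rigid} if it is a leaf, or a subtree of each of $x_0,\dots,x_i$, or a subtree of each of $x_i,\dots,x_n$. Rigid trees have depth at most $h$, and their subtrees are rigid. A common subtree of $x_i$ and $x_{i+1}$ is rigid in one if and only if it is rigid in the other. All subtrees of $x_0$ and $x_n$ are rigid.

Give weight $w(t)=1$ to a rigid tree $t$, and weight $w(s)+w(s')$ to a non-rigid tree $\pr s{s'}$. The \emph{rank} of $t$ is $\lfloor\log_2w(t)\rfloor$, which is at most $\log_2\ell$. A non-rigid tree $t$ has rank $r\geq1$, and at most one of its two halves has rank $r$. Following the halves of rank $r$, we can write $t$ uniquely as
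\[ t=\comb(b,s_1,\dots,s_m),\qquad b=\pr{b_1}{b_2}, \]
where $b$ has rank $r$ while $b_1,b_2$ have smaller rank. We call $b$ the \emph{base} of $t$. Since $w(t)<2^{r+1}$ and $w(b)\geq2^r$, we have $\sum_iw(s_i)<2^r$. In particular each $s_i$ has rank less than $r$.

A base is not rigid, so it is created by an edge of $\gamma$ and destroyed by a later one. Between these two edges, the list $(s_1,\dots,s_m)$ above it is a pile which starts empty and changes by pushes and pops. We apply Lemma \ref{lem-store} to this pile.

Define the \emph{model} $\hat t$ of a component $t$ recursively. If $t$ is rigid, then $\hat t=t$. Otherwise
\[ \hat t=\pr{\pr{\hat b_1}{\hat b_2}}{\Sigma}, \]
where $\Sigma$ is the current store of the pile above $b$, with items $\hat s_i$ of weight $w(s_i)$. We omit $\Sigma$ when $m=0$.

We claim that if $t$ has rank $r$, then its maximal rigid subtrees have depth at most $15r$ in $\hat t$. This is clear for $r=0$, and we argue by induction. Those lying in $b_1$ or $b_2$ have depth at most $2+15(r-1)$. Those lying in a tree $s_i$ of rank $r-\lambda$ have depth at most $1+14\lambda+15(r-\lambda)$, by Lemma \ref{lem-store}(i). Both numbers are at most $15r$, as claimed.

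Let $\hat x_i$ be the forest formed by the models of the components of $x_i$. Then $\hat x_0=x_0$ and $\hat x_n=x_n$. We join $\hat x_i$ to $\hat x_{i+1}$ according to the nature of the corresponding edge of $\gamma$.
\begin{itemize}
\item If it is a split or a merge, or if it creates or destroys a rigid tree, then it involves only rigid components. We use the same operation.
\item If it creates or destroys a base $\pr{b_1}{b_2}$, we pair or unpair $\hat b_1$ and $\hat b_2$.
\item Otherwise it is a push or a pop on the pile above some base. We detach the store, update it by Lemma \ref{lem-store}(ii), and attach it again.
\end{itemize}
Each edge of $\gamma$ concerns at most one pile, so the total length is $O(\ell)$. Only boundedly many extra components are used at a time. The depth bound follows from the claim, together with Lemma \ref{lem-store}(ii) during the updates.
\end{proof}

\begin{prop}\label{prop-straight}
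Let $\gamma$ be a path in $Z_q$ of size at most $\ell$, whose endpoints have depth at most $h$. Then there is a \emph{monotone} path in $Z_{q+O(1)}$ with the same endpoints, of size $O(\ell)$ and of depth at most $h+O(\log\ell)$.
\end{prop}

\begin{proof}
By Proposition \ref{prop-balance}, it is enough to construct a monotone path of size $O(\ell)$, regardless of its depth.

The partitions occurring along $\gamma$ have a common refinement $A$ with at most $d\ell$ pieces. To see this, start from the initial partition and follow $\gamma$. Whenever $\gamma$ splits a piece that belongs to the current refinement, split it in the refinement too. The other edges require no change.

Fix an ordering of the children of each piece. For a tree $t$ occurring along $\gamma$, define $t^A$ recursively. If $f\in A$, put $f^A=f$. If $f\notin A$ is a piece with children $f_1,\dots,f_d$, put $f^A=\comb(f_1^A,\dots,f_d^A)$. Finally put $\pr s{s'}^A=\pr{s^A}{s'^A}$. Extend this notation to forests. Under $z\mapsto z^A$, a pairing becomes a pairing, and a split becomes $d-1$ unpairings. So if $x$ and $y$ are the endpoints of $\gamma$, then $x^A$ and $y^A$ are joined in $Z_q$ by a path of length at most $d\ell$ without splits or merges.

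We next join $x$ to $x^A$ without merges. We convert the components $t$ one at a time, by a depth-first traversal using one auxiliary comb.
\begin{itemize}
\item If $t\in A$, there is nothing to do.
\item If $t$ is a piece not in $A$, split it, assemble its children into their comb, and convert this comb.
\item If $t=\pr s{s'}$, unpair it, put $s'$ on the auxiliary comb and convert $s$. Then exchange $s^A$ with $s'$ and convert $s'$. Finally take $s^A$ back and pair it with $s'^A$.
\end{itemize}
This takes $O(1)$ edges for each vertex of $x^A$, hence $O(\ell)$ edges, and it uses $O(1)$ extra components. We join $y$ to $y^A$ in the same way. The resulting path from $x$ to $y$ through $x^A$ and $y^A$ is monotone.
\end{proof}

\section{The Dehn function of $\Gaaut$}\label{sec-proof}

\subsection{The upper bound}

\begin{lem}\label{lem-triangle}
Let $\gamma$ be a loop in $Z_q$ of size at most $\ell$ and depth at most $h$, which is a product of three monotone paths. Then $\gamma$ has area $O((h+\log\ell)\ell^2)$.
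\end{lem}

\begin{proof}
In this proof, paths denoted by $\alpha$ contain no merge, and paths denoted by $\beta$ contain no split. Write the product of the first two monotone paths as $\alpha_1\beta_1\alpha_2\beta_2$. Proposition \ref{prop-straight} gives a monotone path $\alpha\beta$ with the same endpoints as $\beta_1\alpha_2$, of size $O(\ell)$ and depth at most $h+O(\log\ell)$. The loop $\beta_1\alpha_2\beta^{-1}\alpha^{-1}$ is conjugate to
\[ (\alpha_2\beta^{-1})(\alpha^{-1}\beta_1), \]
which is monotone. By Proposition \ref{prop-monotone}, we can thus replace $\alpha_1\beta_1\alpha_2\beta_2$ by the monotone path $\alpha_1\alpha\beta\beta_2$ at cost $O((h+\log\ell)\ell^2)$.

Doing this once more, with the new path and the third one, turns $\gamma$ into a monotone loop of size $O(\ell)$ and depth at most $h+O(\log\ell)$. We fill it by Proposition \ref{prop-monotone}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-loops}]
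Let $\gamma$ be a loop of length $n$ in $Y_q$. Adding stationary steps, we may assume that $n=2^m$. For each dyadic interval $I\subset[0,n]$ of length $2^j$, we choose a monotone path $\mu_I$ with the same endpoints as $\gamma|_I$. If $j=0$ we take $\gamma|_I$ itself. Otherwise we apply Proposition \ref{prop-straight} to $\gamma|_I$, whose forests are flat and have at most $q$ leaves. All the paths $\mu_I$ lie in one graph $Z_{q+O(1)}$, and $\mu_I$ has size $O(2^j)$ and depth $O(j)$.

If $j\geq1$ and $I',I''$ are the two halves of $I$, then $\mu_{I'}\mu_{I''}\simeq\mu_I$ at cost $O(j4^j)$ by Lemma \ref{lem-triangle}. Moreover $\mu_{[0,n]}$ is a monotone loop, so it has area $O(m4^m)$ by Proposition \ref{prop-monotone}. Hence the area of $\gamma$ is
\[ O\Big(m4^m+\sum_{j=1}^m2^{m-j}\,j\,4^j\Big)=O(m4^m)=O(n^2\log n).\qedhere \]
\end{proof}

\subsection{Proof of Theorem \ref{thmb}}

Compact presentability and the upper bound follow from Theorem \ref{thm-loops} and Proposition \ref{prop-reduction}. For completeness we give a direct argument for the lower bound.

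Let $g\in\Gamma$ and $\xi\in\Omega$. Near $g^{-1}\xi$, the map $g$ has the form $uw\mapsto v\,g'(w)$ with $g'\in G$. The integer $\theta_\xi(g)=|v|-|u|$ depends only on $g$ and $\xi$, and
\[ \theta_\xi(gs)=\theta_\xi(g)+\theta_{g^{-1}\xi}(s). \]
The last term is uniformly bounded for $s\in S$, because $S$ is covered by finitely many cosets of $G^k$. So $\theta_\xi$ is a Lipschitz function on $\Gamma$.

Choose two disjoint cones $uC$ and $u'C$. Let $a\in V_{d,k}$ be supported in $uC$ and satisfy $a(u1w)=u11w$ for all $w$. Let $b$ be the analogous element for $u'$. We may assume that $a,b\in S$. Put $\xi=u111\cdots$ and $\xi'=u'111\cdots$. The Lipschitz map $(\theta_\xi,\theta_{\xi'})\colon\Gamma\to\mathbb{R}^2$ sends $a^ib^j$ to $(i,j)$. It therefore sends the relation $a^nb^na^{-n}b^{-n}$ to the boundary of a square of area $n^2$. The image of a loop of bounded length encloses a bounded signed area, and signed area is additive. Hence $\delta(n)\succcurlyeq n^2$. \qed

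\begin{rmq}
The logarithm enters the proof only through the factor $h$ in Proposition \ref{prop-monotone}. A forest with $N$ leaves and at most $q$ components has depth at least $\log_2(N/q)$. So a quadratic bound, if it holds, cannot be obtained by improving the depth estimate of Section \ref{sec-balance}.
\end{rmq}

\end{document}
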